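\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[left=2cm,right=2cm,top=2cm,height=250mm]{geometry}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Dx{\Delta_x}
\def\Nx{\nabla_x}
\def\Dt{\partial_t}
\def\eb{\varepsilon}
\def\Cal{\mathcal}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\jb}[1]{\langle#1\rangle}

\begin{document}
\title[Quintic wave systems]{Exponential growth of Sobolev norms for defocusing quintic wave systems in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Undamped wave systems with a defocusing nonlinearity of critical quintic growth are studied in the unit ball of $\R^3$ with Dirichlet boundary conditions. We construct such a system together with a $C^\infty$-solution which sends all of its energy to infinite frequency. The solution converges weakly to zero, and every Sobolev norm above the energy level grows exponentially. Hence no polynomial bound holds in this class of equations, and the exponential upper bound for radial solutions is sharp.
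\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{s0}
This paper is concerned with the wave system
\begin{equation}\label{0.eq}
\begin{cases}
\Dt^2u-\Dx u+\nabla F(u)=0,\quad u\big|_{\partial\Omega}=0,\\
\xi_u(0)=\xi_0,\qquad \xi_u:=(u,\Dt u),
\end{cases}
\end{equation}
for an $\R^m$-valued function $u$ in the unit ball $\Omega\subset\R^3$. The potential $F\in C^\infty(\R^m)$ is defocusing and has critical growth:
\begin{equation}\label{0.F}
\begin{cases}
1.\ \ C^{-1}|u|^6\le F(u)\le C|u|^6,\\
2.\ \ u\cdot\nabla F(u)\ge4F(u),\\
3.\ \ |\nabla^kF(u)|\le C_k(1+|u|)^{6-k},\quad k\ge0.
\end{cases}
\end{equation}
We write $\Cal E_s:=[H^{1+s}(\Omega)\cap H^1_0(\Omega)]\times H^s(\Omega)$, so that $\Cal E:=\Cal E_0$ is the energy space.

Global well-posedness of the quintic wave equation in bounded domains was proved by Burq, Lebeau and Planchon \cite{BLP}, see also \cite{BSS}. The heart of their proof is that energy cannot concentrate in finite time. The long-time theory depends on whether it can concentrate as $t\to\infty$. Kalantarov, Savostianov and Zelik \cite{KSZ} excluded this for the scalar equation with a damping term $\gamma\Dt u$: the solution semigroup is asymptotically compact, and its attractor is bounded in $\Cal E_1$. Their argument needs the dissipation integral, and it leaves open whether compactness is due to the damping or already to the defocusing sign. Conditions \eqref{0.F} imply the vector analogues of the hypotheses of their well-posedness theorem.

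Without damping the question is an old one. Haraux \cite[Problem 3.1]{Har}, who dates it to 1976, asks for the cubic string whether a nonzero solution can converge weakly to zero, and whether solutions starting in $\Cal E_1$ stay bounded there. Bourgain \cite{Bou1,Bou2} asked whether, and how fast, the higher Sobolev norms of solutions to Hamiltonian PDEs on compact domains can grow. The local theory typically gives an exponential upper bound. For many subcritical equations it improves to a polynomial one \cite{Bou1}, and this is also known for the energy-critical Schr\"odinger equation on generic irrational tori at small energy \cite{Deng}.

In the opposite direction, large finite growth was obtained in \cite{CKSTT} for the cubic Schr\"odinger equation, and in \cite{KM} for a quasilinear wave equation on Schwarzschild--AdS spacetimes. For unbounded orbits of Schr\"odinger equations see \cite{HPTV,Chen2}. Exponentially growing solutions are known for a perturbation of the Szeg\H o equation \cite{Xu} and, for $1/2<s<3/2$, for the half-wave equation on the circle \cite{Chen1}; both equations are nonlocal. The {\it focusing} quintic wave equation in $\R^3$ has solutions which concentrate in infinite time along the family of ground states \cite{DK}, but such states do not exist under \eqref{0.F}.

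We show that, for systems, the defocusing sign does not prevent concentration, and that concentration can be as fast as the a priori bounds allow.

\begin{theorem}\label{Th0.main} Let $m=34$. There exist a potential $F$ satisfying \eqref{0.F}, a number $\beta>0$ and a radial solution $u\in C^\infty([0,\infty)\times\overline\Omega)$ of \eqref{0.eq} such that, for every $s\ge0$,
\begin{equation}\label{0.growth}
C_s^{-1}e^{\beta st}\le\|\xi_u(t)\|_{\Cal E_s}\le C_se^{\beta st},\quad t\ge0,
\end{equation}
and $\xi_u(t)\rightharpoonup0$ in $\Cal E$ as $t\to\infty$. In particular, this trajectory has no limit points in $\Cal E$ as $t\to\infty$.
\par
Moreover, $\sigma^{-6}F(\sigma u)$ converges as $\sigma\to\infty$ to a positive homogeneous potential, and for any given $\eb>0$ one can arrange that $|u\cdot\nabla F-6F|\le\eb F$.
\end{theorem}

For every $F$ satisfying \eqref{0.F}, the $\Cal E_1$-norm of a radial solution grows at most exponentially (Proposition \ref{Prop1.upper}). The theorem therefore determines the maximal type of growth in this class. We know of no earlier example of exponential growth for an autonomous defocusing wave equation or system with a local nonlinearity in a bounded domain. We stress that $F$ is constructed together with the solution. The scalar equation with the nonlinearity $u^5$ is not covered.

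The mechanism is repeated refocusing. A thin spherical pulse passes through the centre at the times $t=2j$ and is reflected by the boundary in between. Since the equation is critical, the strength of the interaction at the focus does not depend on the thickness of the pulse. This picture goes back to Bahouri and G\'erard \cite{BG}; see \cite{Lau,LL} for refocusing and \cite{BR} for the related scenario in anti-de Sitter space. We make every passage compress the pulse by the same factor, with no loss of energy.

The idea of building the solution first and the potential afterwards, by means of isometric embeddings, is due to Tao \cite{Tao}, who used it to obtain finite time blow-up for supercritical systems. His solution needs to be constructed only in a backward light cone, and it radiates freely out of this cone. In our setting all radiation comes back, and the strictly positive potential produces radiation tails far from the pulse. We therefore start from a fixed polynomial system and add small forces near the foci which cancel these tails exactly. The forces are then shown to be compatible with a {\it positive} potential energy, and are removed by a compactly supported version of Nash's construction \cite{Nash54,Nash56}.

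Section \ref{s1} contains the upper bound and some auxiliary facts. The concentrating solution of the forced system is built in Section \ref{s2}, and the forces are removed in Section \ref{s3}. In Section \ref{s4} we define $F$ and prove Theorem \ref{Th0.main}.

\section{Preliminaries: the upper bound and geometric tools}\label{s1}
We begin with the upper bound. Its proof adapts the classical radial argument of \cite{GSV} to the ball.

\begin{proposition}\label{Prop1.upper} Let $F$ satisfy \eqref{0.F} and let $u$ be a radial solution of \eqref{0.eq} with $\xi_u\in C([0,\infty),\Cal E_1)$. Then
$$
\int_0^t\|u(s)\|^4_{L^{12}}\,ds\le K(1+t),\qquad \|\xi_u(t)\|_{\Cal E_1}\le Ke^{Kt}\|\xi_u(0)\|_{\Cal E_1},
$$
where $K$ depends only on $F$ and on the energy $E$ of $u$.
\end{proposition}
\begin{proof} The function $v=ru$, $r=|x|$, solves $v_{tt}-v_{rr}+r\nabla F(u)=0$. Multiplying by $(1-r)v_r$, we get
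$$
\frac d{dt}\int_0^1(1-r)v_t\cdot v_r\,dr+\int_0^1(1-r)r\big(u\cdot\nabla F-2F\big)dr\le\frac12\int_0^1(|v_t|^2+|v_r|^2)\,dr.
$$
Hence $\int_0^t\int_0^1r|u|^6\,dr\,ds\le CE(1+t)$. Since $r|u|^2\le CE$, it follows that $\|u\|^8_{L^8((0,t)\times\Omega)}\le CE^2(1+t)$. On a time interval of length at most one, the Strichartz estimate \cite{BSS}, \cite[Proposition 2.2]{KSZ} and the H\"older inequality give
$$
\|u\|_{L^4L^{12}}\le C\big(E^{1/2}+\|\nabla F(u)\|_{L^1L^2}\big)\le C\big(1+E^{1/2}+\|u\|_{L^8L^8}^2\|u\|^3_{L^4L^{12}}\big).
$$
Split $[0,t]$ into $C(E)(1+t)$ such intervals with small $L^8$-norm. A continuity argument on each of them gives the first estimate. The second follows from the Gronwall inequality and the bound $\|\nabla F(u)\|_{H^1_0}\le C(1+\|u\|_{L^{12}}^4)\|u\|_{H^2}$.
\end{proof}

From now on we use the null coordinates
$$
y=t-r,\quad z=t+r,\quad \rho=z-y=2r,\quad X=(y,z).
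$$
For radial $u$, the substitution $U=\rho u$, $F=4P$ turns \eqref{0.eq} into
\begin{equation}\label{1.null}
U_{yz}=-\rho\nabla P(U/\rho),\qquad U\big|_{\rho=0}=U\big|_{\rho=2}=0.
\end{equation}
If $P$ is homogeneous of degree six, then $p:=P(U)$ satisfies
\begin{equation}\label{1.tao}
\rho^4U_{yz}\cdot U_y=-p_y,\qquad\rho^4U_{yz}\cdot U_z=-p_z,\qquad\rho^4U_{yz}\cdot U=-6p.
\end{equation}
As in \cite{Tao}, we shall first solve \eqref{1.tao} with some $p>0$ and then recover $P$. These identities involve $U$ only through
$$
\Cal D(U):=\big(|U_y|^2,\ |U_z|^2,\ U\cdot U_{yz}\big).
$$
We call a map $U$ {\it free} if the vectors $U,U_y,U_z,U_{yy},U_{yz},U_{zz}$ are linearly independent at every point.

\begin{proposition}\label{Prop1.nash} Let $V$ be a smooth free map on an open set $\Cal U\subset\R^2$. Let $V_j\to V$ and $g_j\to0$ in $C^\infty(\Cal U)$, where the $\R^3$-valued functions $g_j$ are supported in a fixed compact subset of $\Cal U$. Then, for large $j$, there are smooth maps $h_j$, also supported in a fixed compact subset of $\Cal U$, such that $h_j\to0$ in $C^\infty$ and $\Cal D(V_j+h_j)=\Cal D(V_j)+g_j$.
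\end{proposition}
Indeed, if $h$ is pointwise orthogonal to $U,U_y,U_z$, then $\Cal D'(U)h=2(-h\cdot U_{yy},-h\cdot U_{zz},h\cdot U_{yz})$. So over the open set of free $2$-jets the linearized equation is solved by linear algebra, and $\Cal D$ is infinitesimally invertible. The proposition is then a special case of Nash's implicit function theorem in the form of Gromov \cite[Section 2.3.2]{Gro}. That theorem provides a right inverse which is jointly continuous in the map and the right-hand side, does not change the map when the right-hand side is zero, and is local on balls of any prescribed radius. The last two properties give the assertion on supports.

The next lemma will be used to solve the first two equations in \eqref{1.tao}. Put
$$
\Lambda_1q(y):=\int\rho^{-4}q_y\,dz,\qquad\Lambda_2q(z):=\int\rho^{-4}q_z\,dy.
$$
\begin{lemma}\label{Lem1.marg} Let $\Cal V\subset\{y<z\}$ be open and connected, and let $I_1,I_2$ be compact subsets of its projections to the $y$- and $z$-axes. For smooth $m_i$ supported in $I_i$ with $\int m_1+\int m_2=0$, there is a smooth $q$, linear in $(m_1,m_2)$ and supported in a fixed compact subset of $\Cal V$, such that $\Lambda_iq=m_i$ and $\|q\|_{C^k}\le C_k\|(m_1,m_2)\|_{C^k}$ for all $k\ge0$.
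\end{lemma}
\begin{proof} Let $\pi_1,\pi_2$ be polynomials such that $\int\pi_1\Lambda_1q+\int\pi_2\Lambda_2q=0$ for all $q\in C_0^\infty(\Cal V)$. This is equivalent to
$$
(z-y)(\pi_1'(y)+\pi_2'(z))=4(\pi_2(z)-\pi_1(y)).
$$
Expanding at $y=z$, we see that this holds exactly when $\pi_1=\pi_2=const$. Therefore, after subtracting the images of five fixed functions with suitable coefficients, we may assume that the moments of $m_1$ and $m_2$ of order at most two vanish.

Then $m_1=c'''$ with $c$ compactly supported. Applying a partition of unity to $c$, we may assume that $\operatorname{supp}c\times I\subset\Cal V$ for some interval $I$. Take $b\in C_0^\infty(I)$ with $\int b=0$ and $\int zb=1$. For $q=\rho^5c''(y)b(z)$ we have $\Lambda_1q=c'''$ and $\Lambda_2q=0$. The function $m_2$ is treated symmetrically.
\end{proof}

To recover $P$ we need $U/|U|$ to separate points. Let $J=(\frac12,\frac34)$ and
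$$
\Cal O_0=\{-3<y<z<3\},\quad\Cal O_1=\{-6<y<z<6,\ \ y\in J\text{ or }z\in J\},\quad\Cal O=\Cal O_0\cup\Cal O_1.
$$
These sets are connected, and every line $y=const$ or $z=const$ meets $\Cal O$ in an interval.

\begin{definition}\label{Def1.nd} Let $K\subset\Cal O$ be compact. A nowhere vanishing map $V$, defined on a subset of $\{y<z\}$ containing $\Cal O$, is {\it nondegenerate on $K$} with constant $c>0$ if
\par
1. the Gram determinant of $V,V_y,V_z,V_{yy},V_{zz}$ is at least $c$ on $K$;
\par
2. the direction $\hat V=V/|V|$ satisfies $|\hat V(X)-\hat V(X_0)|\ge c\min\{1,|X-X_0|\}$ for all $X_0\in K$ and all $X$ in the domain of $V$.
\end{definition}
This property persists under perturbations which are small relative to $|V|$ everywhere and small in $C^2$ near $K$. For a curve $\gamma$ we write $[\gamma](y,z):=\gamma(z)-\gamma(y)$. With $\jb s=1+|s|$, we set
$$
\Gamma(s):=\frac{(1,s,\dots,s^5)}{(1+s^2)^4}\in\R^6,\qquad d(y,z):=\min\Big\{\int_y^z\jb s^{-4}ds,\ \jb y^{-3}+\jb z^{-3}\Big\}.
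$$
\begin{lemma}\label{Lem1.curve} There is $\eb_0>0$ with the following property. Let $\gamma$ be a smooth curve on an interval containing $[-7,7]$ such that
\begin{equation}\label{1.close}
\gamma=\Gamma\ \text{ on }[-4,4],\qquad|\partial_s^n(\gamma-\Gamma)|\le\eb_0\jb s^{-3-n},\quad n\le2.
\end{equation}
Then $|[\gamma]|\ge cd$, and $[\gamma]$ is nondegenerate on every compact $K\subset\Cal O$, with constants independent of $\gamma$. On $\Cal O\setminus\Cal O_0$ the constant is also independent of $K$.
\end{lemma}
\begin{proof} Let $e=(0,\dots,0,1)$. In the parameter $\int\jb s^{-4}ds$ the real line closes up to a circle, on which $d$ is comparable to the distance. Since $\jb s^4\Gamma'\to-3e$ as $s\to\pm\infty$, the curve $\Gamma$ is a $C^1$-embedding of this circle. Thus $|[\Gamma]|\ge cd$, and the direction of $[\Gamma]$ extends continuously to $\{-\infty\le y\le z\le\infty\}$. Its boundary values are the directions of $\Gamma'(y)$, $\Gamma(z)$, $-\Gamma(y)$ and $\pm e$.

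By Hermite interpolation, any at most six vectors consisting of values and consecutive derivatives of $\Gamma$ at distinct points, possibly together with $e$, are linearly independent. This gives condition 1 of Definition \ref{Def1.nd} for $[\Gamma]$ on compact subsets of $\{y<z\}$. It also shows that the direction at a finite point, on the diagonal or not, is taken at no other point. Condition 2 follows by compactness.

By \eqref{1.close}, $|[\gamma]-[\Gamma]|\le C\eb_0d$. The set $\Cal O\setminus\Cal O_0$ is relatively compact in $\{y<z\}$, so there the assertion follows by perturbation. Let $X_0\in\Cal O_0$. On $[-4,4]^2$ we have $[\gamma]=[\Gamma]$. Outside this square, the directions of $[\Gamma]$ stay at a fixed positive distance from those on $\overline{\Cal O_0}$. For small $\eb_0$ the same holds for $[\gamma]$.
\end{proof}

\section{A concentrating solution of the forced system}\label{s2}
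Write $v=(v_1,v_2,v_3,v_4)\in\R^2\times\R^6\times\R^6\times\R^6=\R^{20}$, and regard $\Gamma$ as a curve in the third block. Let
$$
\mathfrak q(v):=|v|^2+v_2\cdot v_3+v_3\cdot v_4,\qquad P_0:=\mathfrak q^3,\qquad\Cal N(\psi):=-\rho\nabla P_0(\psi/\rho).
$$
The form $\mathfrak q$ is positive definite. For small $\kappa$ and much smaller $\delta$, we look for a solution of
\begin{equation}\label{2.forced}
\psi_{yz}=\delta\kappa\,\Cal N(\psi)+\delta\Phi,\qquad\psi\big|_{\rho=0}=\psi\big|_{\rho=2}=0,
\end{equation}
which has thickness $\lambda_j:=e^{-\delta j}$ after the passage through the centre at $t=2j$.

We first introduce suitable norms. Let $\delta\le1/10$, fix $j_0$ with $\lambda_{j_0}\le1/100$, and put $\Sigma=\{2j_0-1\le y\le z\le y+2\}$. For $s\in[2j-1,2j+1)$ define
$$
\lambda(s)=\lambda_j,\qquad\ell(s)=\lambda_j+|s-2j|,\qquad h(s)=\lambda^{7/2}\ell^{-3}.
$$
On $\Sigma$ we write $\lambda=\lambda(y)$, $\ell_-=\min\{\ell(y),\ell(z)\}$ and $w=\ell_-^{-1}(\rho+\ell_-)^{-1}$. Then $\ell(y)+\ell(z)\le C(\rho+\ell_-)$, and
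\begin{equation}\label{2.w}
w\le\frac C{\ell(y)\ell(z)}\ \text{ on }\Sigma,\qquad w\le\frac C{\ell_-}\ \text{ outside the squares }[2j-1,2j+1]^2.
\end{equation}
With $D^{a,b}=\ell(y)^a\ell(z)^b\partial_y^a\partial_z^b$, the norms of a profile $\Psi(s)$, a source $Q(y,z)$ and a wave $\psi(y,z)$ are
\begin{gather*}
\|\Psi\|_k=\max_{n\le k}\sup\frac{\ell^n|\partial_s^n\Psi|}h,\qquad\|Q\|_k=\max_{a+b\le k}\sup\frac{|D^{a,b}Q|}{\lambda^{13/2}w^4},\\
\tn\psi_k=\max_{a+b\le k+1}\sup\frac{|D^{a,b}\psi|}{\lambda^{1/2}}+\max_{a+b\le k}\sup\frac{|D^{a,b}(\psi/\rho)|}{\lambda^{3/2}w}.
\end{gather*}
Sources on $\Sigma$ are extended by zero for $\rho>2$, and we set
$$
\Cal RQ(s):=\iint_{y<s<z}Q\,dy\,dz\quad(s\ge2j_0+1),\qquad\Cal IQ(y,z):=\int_y^z\int_z^\infty Q(y',z')\,dz'\,dy'.
$$
The same formulas will be used on the half-plane $\{y\le z\}$. The function $\psi=[\Psi]+\Cal IQ$ solves $\psi_{yz}=Q$ and vanishes for $\rho=0$. It vanishes for $\rho=2$ if and only if
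\begin{equation}\label{2.dir}
\Psi(s-2)-\Psi(s)=\Cal RQ(s).
\end{equation}

\begin{lemma}\label{Lem2.est} With constants independent of $\delta$ and $j_0$,
\begin{gather}
\|\Cal RQ\|_{k+1}\le C_k\|Q\|_k,\qquad\tn{[\Psi]+\Cal IQ}_k\le C_k(\|\Psi\|_{k+1}+\|Q\|_k),\label{2.lin}\\
|\Cal IQ(y,z)|\le C\|Q\|_0\min\Big\{\int_y^z\frac h\ell\,ds,\ h(z)\Big\},\label{2.I}\\
\|\Cal N(\psi)-\Cal N(\tilde\psi)\|_{k+1}\le C_k(\tn\psi_k+\tn{\tilde\psi}_k)^4\tn{\psi-\tilde\psi}_k.\label{2.non}
\end{gather}
\end{lemma}
\begin{proof} Let $\|Q\|_k\le1$ and $\|\Psi\|_{k+1}\le1$. The integral of $\ell^{-4}$ over an interval of length two is at most $C\lambda^{-3}$. By \eqref{2.w}, the square containing $s$ contributes at most $Ch(s)$ to $\Cal R|Q|(s)$, and the remaining region contributes at most $C\lambda^{7/2}$. Next,
\begin{equation}\label{2.dR}
(\Cal RQ)'(s)=\int_s^{s+2}Q(s,z)\,dz-\int_{s-2}^sQ(y,s)\,dy,
\end{equation}
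and the first derivatives of $\Cal IQ$ are similar integrals along null lines. Each of these integrals is bounded by $Ch/\ell$. Further differentiation produces integrals of the same kind and boundary terms at $(s,s)$, $(s,s+2)$ and $(s-2,s)$. At these points $\lambda^{13/2}w^4\le Ch\ell^{-2}$. This proves \eqref{2.I} and the estimate for $\Cal R$.

The mixed derivatives of $\psi=[\Psi]+\Cal IQ$ are derivatives of $Q$, so altogether
$$
|D^{a,b}\psi|\le C(h(y)+h(z)),\qquad a+b\le k+1.
$$
The bounds for $u=\psi/\rho$ follow directly if $\rho\ge\ell_-/2$. Otherwise they follow from $u=\int_0^1\psi_z(y,y+\tau\rho)\,d\tau$.

Finally, Euler's identity gives
$$
\partial_z\Cal N=4\nabla P_0(u)-\nabla^2P_0(u)\psi_z,\qquad\partial_y\Cal N=-4\nabla P_0(u)-\nabla^2P_0(u)\psi_y,
$$
and $\Cal N=-\frac15\nabla^2P_0(u)\psi$. Since $(\ell(y)+\ell(z))\lambda w\le C$, the Leibniz rule yields \eqref{2.non}.
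\end{proof}

We now choose the main part $\Pi=(\Pi_1,\Pi_2,0,0)$ of the pulse. Let $\Pi_1(s)=\varphi(s)(\cos s,\sin s)$, where $\varphi$ is smooth, positive on $(0,1)$ and zero elsewhere. Then $\Pi_1'\ne0$ on $(0,1)$ and $[\Pi_1]\ne0$ on $\Cal O_1$. The component $\Pi_2\in C_0^\infty(0,\frac14)$ is used to shape the accumulated radiation tail
$$
T(s):=\int_0^\infty e^{-\tau/2}\Cal RN_\Pi(e^\tau s)\,d\tau,\quad|s|\ge2,\qquad N_\Pi:=\Cal N([\Pi])\ \text{ on }\{y\le z\}.
$$
Note that $T_4=0$. Fix $\chi\in C_0^\infty(-5,5)$ with $\chi=1$ on $[-4,4]$.

\begin{lemma}\label{Lem2.tail} One can choose $\Pi_2$ so that $\chi\Gamma+(1-\chi)T_3$ satisfies \eqref{1.close} with $\eb_0/2$ in place of $\eb_0$.
\end{lemma}
\begin{proof} For $s\notin[0,1]$, integration gives $\Cal RN_\Pi(s)=\frac13\int\nabla P_0(\Pi(s'))(s-s')^{-3}ds'$. The third block of $\nabla P_0(\Pi)$ is $3(|\Pi_1|^2+|\Pi_2|^2)^2\Pi_2$. For $c>0$ the map $v\mapsto(c+|v|^2)^2v$ is a diffeomorphism of $\R^6$, so this block can be any function in $C_0^\infty((0,\frac14),\R^6)$.

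Let it approximate a combination of derivatives of the Dirac mass at $0$. Then $T_3$ approximates any prescribed finite sum $\sum_{n\ge3}c_ns^{-n}$ on $|s|\ge4$, in the weighted norm of \eqref{1.close}. The partial sums of the Laurent series of $\Gamma$ at infinity have this form and converge to $\Gamma$ in the same norm.
\end{proof}

From now on $\Pi$ is fixed. Take a smooth $\vartheta$ with $\vartheta=1$ for $s\le0.6$ and $\vartheta=0$ for $s\ge0.65$. Take also $b_1\in C_0^\infty(0.5,0.55)$ and $b_2\in C_0^\infty(0.7,0.75)$ with integral one. For $g$ supported in $[-5.6,5.6]$, put
$$
\Cal Kg(y,z):=(\vartheta g)'(y)\,b_2(z)-b_1(y)\big((1-\vartheta)g\big)'(z).
$$
Then $\Cal Kg$ is supported in a fixed compact subset of $\Cal O_1$, and $\Cal R\Cal Kg=g$.

A superscript $j$ denotes rescaling at the $j$th focus. For profiles and sources,
$$
\Psi^j(s)=\lambda_j^{-1/2}\Psi(2j+\lambda_js),\qquad Q^j(y,z)=\lambda_j^{3/2}Q(2j+\lambda_jy,2j+\lambda_jz),
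$$
and waves are rescaled with the same factor as profiles.

The next proposition contains a free function $\Phi_*$, which will be chosen in Section \ref{s3}. The symbols $O(\cdot)$ and $O_\kappa(\cdot)$ refer to each $C^k$-norm on the set in question. The constants in $O(\cdot)$ are independent of $\kappa$, $\Phi_*$, $\delta$ and $j$. Those in $O_\kappa(\cdot)$ may depend on $\kappa$ and $\Phi_*$, but not on $\delta$ or $j$.

\begin{proposition}\label{Prop2.main} Let $\kappa>0$ be small, let $\Phi_*\in C_0^\infty(\Cal O,\R^{20})$ satisfy $\Cal R\Phi_*=0$, and let $\delta\le\delta_0(\kappa,\Phi_*)$. Then \eqref{2.forced} has a smooth solution $\psi=[\Psi]+\Cal I\psi_{yz}$ on $\Sigma$, with all norms $\tn\psi_k$ finite, such that:
\par
1. The force is supported in the rescaled copies of $\Cal O$ with $j>j_0$. There $\Phi^j=\Cal Kg^j+\Phi_*$ with $\operatorname{supp}g^j\subset[-5.6,5.6]$, and
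\begin{equation}\label{2.work}
\iint_{\Cal O}\Phi^j\cdot(\psi^j_y+\psi^j_z)\,dy\,dz=0.
\end{equation}
\par
2. The sequences $\Psi^j$, $g^j$ and $\psi^j$ converge in $C^\infty_{loc}$ as $j\to\infty$.
\par
3. On $[-4,4]$ we have $\Psi^j_3=\kappa\Gamma$ and $\Psi^j_4=0$. For large $j$ and arguments in $[-7,7]$,
\begin{equation}\label{2.exp}
\begin{gathered}
\psi^j=[\Psi^j]+O_\kappa(\delta),\qquad\Psi^j=\Pi+\kappa\chi\Gamma+\kappa(1-\chi)T+O(\kappa^2)+O_\kappa(\delta),\\
g^j=g_*+\kappa\tilde g+O(\kappa^2)+O_\kappa(\delta),
\end{gathered}
\end{equation}
where $g_*=\frac12\Pi-s\Pi'-\kappa\chi\Cal RN_\Pi$ and $\tilde g=\frac12\chi\Gamma-s(\chi\Gamma)'+s\chi'T$.
\par
4. Let $K\subset\Cal O$ be compact and $\Sigma_j=\{-\lambda_j^{-2/3}\le y<z\le\lambda_j^{-2/3}\}$. If $\delta$ is small enough, depending also on $K$, and $j$ is large, then the map $\kappa^{-1}\psi_3^j$ on $\Sigma_j$ is nondegenerate on $K$. The constant is independent of $\kappa$, $\delta$ and $j$, and on $\Cal O\setminus\Cal O_0$ it is also independent of $K$.
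\end{proposition}
\begin{proof} {\it Step 1: the ansatz.} The unknowns are a source $N$ on $\Sigma$ and a sequence of amplitudes $\sigma=(\sigma_j)_{j\ge j_0}$. Define
\begin{equation}\label{2.ansatz}
\Theta(s)=\delta\kappa\sum_{i\ge1}\Cal RN(s+2i),\qquad\Psi^j=\sigma_j\Pi+\kappa\chi\Gamma+(1-\chi)\Theta^j\quad(|s|\le\lambda_j^{-1}),
\end{equation}
and $g(s)=\delta^{-1}(\Psi(s-2)-\Psi(s))-\kappa\Cal RN(s)$. Since $\Theta(s-2)-\Theta(s)=\delta\kappa\Cal RN(s)$, we have for $j>j_0$
\begin{equation}\label{2.g}
g^j=\frac{\sigma_{j-1}A\Pi-\sigma_j\Pi}\delta+\kappa\frac{A-1}\delta(\chi\Gamma)+\frac{\chi(s)-\chi(e^{-\delta}s)}\delta A\Theta^{j-1}-\kappa\chi(\Cal RN)^j,
\end{equation}
where $Af(s)=e^{\delta/2}f(e^{-\delta}s)$. In particular, $g^j$ is supported in $[-5.6,5.6]$. Define $\Phi$ as in assertion 1, and put
$$
\psi=[\Psi]+\delta\,\Cal I(\kappa N+\Phi).
$$
Then \eqref{2.dir} holds, so $\psi$ solves \eqref{2.forced} provided that $N=\Cal N(\psi)$.

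For $\lambda_j\le|s-2j|\le1$ we have $\ell(s+2i)\ge\ell(s)/2$. Also $\delta\sum_i\lambda_{j+i}^{7/2}\le C\lambda_j^{7/2}$. Thus $\|\Theta\|_{k+1}\le C_k\kappa\|N\|_k$ on this set, uniformly in $\delta$. Let $\Pi_*$ be the train of pulses whose rescalings all equal $\Pi$. By \eqref{2.lin} and \eqref{2.g}, the affine map $(N,\sigma)\mapsto\psi$ satisfies
\begin{equation}\label{2.aff}
\begin{gathered}
\tn{\psi-[\Pi_*]}_k\le C_k\big(\kappa+\kappa\|N\|_k+\|\sigma-1\|_\infty\big)+O_\kappa(\delta),\\
\tn{\psi-\tilde\psi}_0\le C\big(\kappa\|N-\tilde N\|_0+\|\sigma-\tilde\sigma\|_\infty\big).
\end{gathered}
\end{equation}

{\it Step 2: the fixed point.} Let $W=\delta\kappa\rho^{-4}P_0(\psi)$, $E_*=\frac12\int|\Pi'|^2$ and
$$
E_j=\int_{2j-1}^{2j+1}\Big(\frac12|\psi_y|^2+W\Big)\Big|_{z=2j+1}dy.
$$
Consider the map
$$
(N,\sigma_j)\mapsto\Big(\Cal N(\psi),\ \sigma_j-\frac{E_j-E_*}{2E_*}\Big)
$$
on the set of continuous $N$ with $\|N\|_0\le R$ and sequences with $\|\sigma-1\|_\infty\le1/4$. On the segment defining $E_j$,
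$$
\psi_y=-\Psi'(y)-\delta\kappa\int_{2j+1}^{y+2}N(y,z)\,dz.
$$
Moreover, $\Pi'$ is pointwise orthogonal to the derivatives of the other terms of $\Psi^j$. Hence, for $\delta\le\kappa$, the difference $E_j-\sigma_j^2E_*$ and its Lipschitz constant are at most $C_R\kappa^2$.

The function $\sigma-(\sigma^2-1)/2$ fixes $1$ and has derivative at most $1/4$ in modulus for $|\sigma-1|\le1/4$. By \eqref{2.non} and \eqref{2.aff}, we can fix $R$, and then take $\kappa$ and $\delta$ small, so that the map preserves our set and is a contraction in the norm $\|N\|_0+\kappa^{-1/2}\|\sigma\|_\infty$.

At the fixed point $E_j=E_*$, so $\sigma_j=1+O(\kappa^2)$. Estimate \eqref{2.non} gains one derivative, and induction on $k$ gives
\begin{equation}\label{2.N}
\|N-\Cal N([\Pi_*])\|_k\le C_k\kappa+O_\kappa(\delta),\qquad k\ge0.
\end{equation}
Now integrate the identity
$$
\partial_z\big(\tfrac12|\psi_y|^2+W\big)+\partial_y\big(\tfrac12|\psi_z|^2+W\big)=\delta\Phi\cdot(\psi_y+\psi_z)
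$$
over $\Sigma\cap\{|z-2j|\le1\}$. The fluxes through $\rho=0$ and $\rho=2$ vanish and $E_j=E_{j-1}$, so \eqref{2.work} follows.

{\it Step 3: convergence.} By \eqref{2.N}, every sequence $j_n\to\infty$ has a subsequence along which $(N^{j_n+i},\sigma_{j_n+i})$ converges in $C^\infty_{loc}\times\R$ for all $i\in\mathbb Z$. By \eqref{2.w}, the contributions from outside the squares to the rescaled integrals $\Cal R$ and $\Cal I$ tend to zero. For the same reason $E_j-\frac12\int_{2j-1}^{2j+1}|\Psi'|^2\to0$.

By dominated convergence, the limit is a two-sided sequence $(N^i,\sigma_i)$ which solves the same fixed point problem on the half-plane. In that problem
\begin{equation}\label{2.Theta}
\Theta^i(s)=\delta\kappa\sum_{n\ge1}e^{-\delta n/2}(\Cal RN)^{i+n}(e^{\delta n}s)
\end{equation}
and $E_i=\frac12\int_\R|(\Psi^i)'|^2$. The estimates of Steps 1 and 2 apply to it with $\lambda=1$ and $\ell=\jb s$. So its solution in our set is unique. The problem is invariant under shifts of $i$, so this solution does not depend on $i$. This proves assertion 2, and also that $\sigma_j-\sigma_{j-1}\to0$.

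{\it Step 4: expansions.} Formula \eqref{2.Theta} also holds before passing to the limit. Let $2\le|s|\le\lambda_j^{-2/3}$. In the formula for $\Theta^j$ we replace $N$ by $\Cal N([\Pi_*])$, using \eqref{2.N}.

We then replace $\Cal R\Cal N([\Pi_*])$ near the $i$th focus, $i>j$, by the rescaled function $\Cal RN_\Pi$. In the original variables the two differ by integrals over $\rho\ge1/2$, which are $O(\lambda_i^{7/2})$. In \eqref{2.dR} the difference comes only from a neighbouring pulse. This pulse lies entirely inside or entirely outside the interval of integration, so all derivatives of the difference are $O(\lambda_i^{7/2})$ as well. Relative to the weight $h$, this error tends to zero in our range of $s$.

What remains is a Riemann sum for $T$. Thus, for large $j$,
\begin{equation}\label{2.tail}
\jb s^{3+n}\big|\partial_s^n(\kappa^{-1}\Theta^j-T)\big|\le C_n\kappa+O_\kappa(\delta),\qquad2\le|s|\le\lambda_j^{-2/3}.
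\end{equation}
Together with \eqref{2.ansatz}, \eqref{2.g} and $\sigma_j-\sigma_{j-1}\to0$, this gives the expansions of $\Psi^j$ and $g^j$. In particular, at late times $\|\psi_{yz}\|_k=O_\kappa(\delta)$, which gives the expansion of $\psi^j$.

By \eqref{2.tail} and Lemma \ref{Lem2.tail}, the curve $\kappa^{-1}\Psi_3^j$ satisfies \eqref{1.close}. By \eqref{2.I}, $|\psi^j-[\Psi^j]|\le O_\kappa(\delta)\,d$ on $\Sigma_j$. So assertion 4 follows from Lemma \ref{Lem1.curve}.
\end{proof}

\section{Removing the force}\label{s3}
In this section we work on $\Cal O$ in the rescaled variables. The letters $\psi,\Psi,g,\Phi$ now denote the limits of $\psi^j,\Psi^j,g^j,\Phi^j$.

The force does no total work, but it moves energy between null lines. We first show that the same transfer can be produced by a positive potential energy. This is possible because $\Pi$ is supported in $s\ge0$. Compression towards $s=0$ then moves energy to earlier times, which is what a repulsive potential near the centre does.

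\begin{proposition}\label{Prop3.pos} For every small $\kappa$ there are a function $\Phi_*$ as in Proposition \ref{Prop2.main} and a compact set $K_0\subset\Cal O$ such that, for small $\delta$, the equations
\begin{equation}\label{3.q}
\Lambda_1q=m_1:=-\int\Phi\cdot\psi_y\,dz,\qquad\Lambda_2q=m_2:=-\int\Phi\cdot\psi_z\,dy
\end{equation}
have a solution $q=O_\kappa(1)$, supported in $K_0$, with $\kappa P_0(\psi)+q>0$ on $K_0$.
\end{proposition}
\begin{proof} We have $g_*'\cdot\Pi'=-(\omega_0+\kappa\omega_1)'$, where
$$
\omega_0=\tfrac12s|\Pi'|^2,\qquad\omega_1(s)=\int_{-\infty}^s(\Cal RN_\Pi)'\cdot\Pi'.
$$
The function $\omega_1$ is supported in $[0,1]$. Indeed, by the half-plane version of \eqref{2.dR},
$$
\int_\R(\Cal RN_\Pi)'\cdot\Pi'=\iint_{y<z}(\partial_y+\partial_z)\big(\rho^{-4}P_0([\Pi])\big)\,dy\,dz=0.
$$
Let $\eb_1>0$ be a small number, independent of $\kappa$, to be fixed below. Since $\omega_1$ is flat at $0$ and $1$, there is $\chi_1\in C_0^\infty(0,1)$ with $|((1-\chi_1)\omega_1)'|\le\eb_1$. Since $\omega_0>0$ on $(0,1)$, the function $\omega:=\omega_0+\kappa\chi_1\omega_1$ is nonnegative for small $\kappa$.

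Take $0\le\theta\in C_0^\infty(1,2)$ with integral one, put $\theta_\eta=\eta^{-1}\theta(\cdot/\eta)$, and define
$$
q_+:=\tfrac12\rho^4\theta_\eta(\rho)\,\omega\big(\tfrac{y+z}2\big)\ge0.
$$
Writing $s_\pm=s\pm\rho/2$, we find
$$
(\Lambda_1+\Lambda_2)q_+(s)=\frac12\int\Big[\theta_\eta\frac{\omega'(s_+)+\omega'(s_-)}2-\Big(\theta_\eta'+\frac{4\theta_\eta}\rho\Big)\big(\omega(s_+)-\omega(s_-)\big)\Big]d\rho.
$$
As $\eta\to0$, this converges uniformly to $\frac12(1+1-4)\omega'=-\omega'$. Fix $\eta=\eta(\kappa)<1$ so that
$$
f:=g_*'\cdot\Pi'-(\Lambda_1+\Lambda_2)q_+\quad\text{satisfies}\quad|f|\le2\eb_1\kappa.
$$

The role of $\Phi_*$ is to distribute the transfer correctly between the two families of null lines. Let
$$
B:=\big(\vartheta f+\Lambda_1q_+-(\vartheta g_*)'\cdot\Pi'\big)\frac{\Gamma'}{\kappa|\Gamma'|^2}.
$$
This function takes values in the third block and is supported in $[-1,2]$. Choose $b_-\in C_0^\infty(-3,-2)$ and $b_+\in C_0^\infty(2,3)$ with integral one, and put
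$$
\Phi_*:=B(y)b_+(z)+b_-(y)B(z)-b_-(y)b_+(z)\int B.
$$
Then $\int\Phi_*\,dz=B(y)$ and $\int\Phi_*\,dy=B(z)$, so $\Cal R\Phi_*=0$.

Recall that $\Psi_3=\kappa\Gamma$ exactly on the support of $B$. With $\vartheta_1=\vartheta$ and $\vartheta_2=1-\vartheta$, the first formula in \eqref{2.exp} gives
$$
m_i-\Lambda_iq_+=\vartheta_if+\big[(\vartheta_ig)'\cdot\Psi'-(\vartheta_ig_*)'\cdot\Pi'\big]+O_\kappa(\delta),\qquad i=1,2.
$$
The bracket is $O(\kappa^2)+O_\kappa(\delta)$. Indeed, the terms of order $\kappa$ coming from \eqref{2.exp} vanish, because the first two blocks of $\tilde g$ and of $\chi\Gamma+(1-\chi)T$ are zero on $[-4,4]$.

The first two terms on the right are supported in $[-5.6,0.65]$ for $i=1$ and in $[0.6,5.6]$ for $i=2$. These are compact subsets of the projections of $\Cal O_1$. By \eqref{2.work}, the integrals of the left-hand sides add up to zero. So, after moving an $O_\kappa(\delta)$ multiple of a fixed bump function into the remainder, we may apply Lemma \ref{Lem1.marg} in $\Cal O_1$ to the first two terms, and in $\Cal O$ to the remainder. This gives a solution
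$$
q=q_++q_1+O_\kappa(\delta),\qquad|q_1|\le C(\eb_1+\kappa)\kappa+O_\kappa(\delta).
$$
Here $q_1$ is supported in a compact subset of $\Cal O_1$, and neither this subset nor $C$ depends on $\kappa$ or $\eb_1$.

On that subset $P_0(\psi)\ge c>0$, because $[\Pi_1]\ne0$. Thus $|q_1|\le\frac12\kappa P_0(\psi)$ if $\eb_1$, $\kappa$ and $\delta$ are small. On the whole support of $q$ we have $P_0(\psi)\ge c(\kappa)>0$ by assertion 4 of Proposition \ref{Prop2.main}. This absorbs the last term for small $\delta$.
\end{proof}

Applying Lemma \ref{Lem1.marg} once more, with \eqref{2.work}, we obtain functions $q^j\to q$ which solve \eqref{3.q} for $\Phi^j,\psi^j$. Define
$$
a=-2\int_{-\infty}^z(\Phi\cdot\psi_y+\rho^{-4}q_y)\,dz,\quad b=-2\int_{-\infty}^y(\Phi\cdot\psi_z+\rho^{-4}q_z)\,dy,\quad c=-\Phi\cdot\psi-6\rho^{-4}q,
$$
and put $G=(a,b,c)$ and $p=\delta(\kappa P_0(\psi)+q)$. Define $G^j$ and $p^j$ in the same way.

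By \eqref{3.q}, and since null lines meet $\Cal O$ in intervals, $G$ and $G^j$ have compact support in $\Cal O$. We enlarge $K_0$, independently of $\delta$, so that it contains these supports and those of $q^j$ and $\Phi^j$. A direct computation using \eqref{2.forced} shows that
\begin{equation}\label{3.goal}
\Cal D(U)=\Cal D(\psi)+\delta G\quad\text{implies \eqref{1.tao}},
\end{equation}
and likewise with the superscript $j$. Fix compact sets $K_1,K_2\subset\Cal O$, independent of $\delta$, with $K_0\subset\operatorname{int}K_1$ and $K_1\subset\operatorname{int}K_2$.

\begin{proposition}\label{Prop3.nash} Let $\kappa$ and then $\delta$ be small. There are smooth maps $U$ and, for large $j$, $U^j$ from $\Cal O$ to $\R^{34}$ which satisfy \eqref{1.tao} with $p$ and $p^j$ respectively. They equal $(\psi,0)$ and $(\psi^j,0)$ outside $K_1$. Moreover, $U^j\to U$ in $C^\infty$ and $\|U_3-\psi_3\|_{C^2}\le C(\kappa)\delta$.
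\end{proposition}
\begin{proof} {\it Step 1: $\psi$ is free on $K_1\setminus K_0$.} The five vectors $\psi,\psi_y,\psi_z,\psi_{yy},\psi_{zz}$ are independent, since their third blocks are. Outside $K_0$, the vector $\psi_{yz}$ is a nonzero multiple of $\nabla\mathfrak q(\psi)$. The third and fourth blocks of $\nabla\mathfrak q(\psi)$ are
$$
2\psi_3+\psi_2+\psi_4\qquad\text{and}\qquad2\psi_4+\psi_3.
$$
Suppose that $\nabla\mathfrak q(\psi)$ is a combination of the five vectors.

At a point of $\Cal O_0$, the third block shows that the coefficients are $O_\kappa(1)$. There $\psi_4=O_\kappa(\delta)$, so the fourth block gives $\psi_3=O_\kappa(\delta)$. This is impossible for small $\delta$.

At a point of $\Cal O\setminus\Cal O_0$ we have $[\Pi_2]=0$. Hence $\psi_2=O(\kappa)$ and $\psi_3=O(\kappa)$, while $\psi_4=O(\kappa^2)$ because $T_4=0$. The nondegeneracy constant is absolute on this set, so the third block shows that the coefficients are $O(1)$. The fourth block then gives $\psi_3=O(\kappa^2)$, contradicting $|\psi_3|\ge c\kappa$. This is the last restriction on $\kappa$.

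{\it Step 2: shortening.} Take $0\le\zeta\in C_0^\infty(\operatorname{int}K_1)$ with $\zeta=1$ on $K_0$, and let $M=2+\sup(|a|+|b|+|c|)$. By the independence of the five vectors, there is a smooth field $n=O_\kappa(1)$ on $K_1$ with
$$
n\cdot\psi=n\cdot\psi_y=n\cdot\psi_z=0,\qquad n\cdot\psi_{yy}=n\cdot\psi_{zz}=1.
$$
Put $\tau=\delta M\zeta^2$ and $V_0=\psi+\tau n$. Using the formula for $\Cal D'$ and $\psi_{yz}=O_\kappa(\delta)$, we get
$$
\big|\Cal D(V_0)-\Cal D(\psi)+2\tau(1,1,0)\big|\le C(\kappa)\delta^2\zeta^2.
$$
Let $(d_1,d_2,d_3)=\Cal D(\psi)+\delta G-\Cal D(V_0)$. For small $\delta$, the four functions
\begin{equation}\label{3.alpha}
\alpha_1=d_1-\tau,\quad\alpha_2=d_2-\tau,\quad\alpha_3=\tfrac12(\tau-d_3),\quad\alpha_4=\tfrac12(\tau+d_3)
\end{equation}
are at least $\delta\zeta^2/2$, and they vanish outside $\operatorname{supp}\zeta$.

At the zeros of $\zeta$, the maps $V_0$ and $\psi$ have the same $2$-jet. By Step 1, the points of $K_1$ where $V_0$ is not free form a compact subset of $\{\zeta>0\}$. Let $\zeta_1\in C_0^\infty(\{\zeta>0\})$ equal one near this subset. Then
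$$
V:=\big(V_0,\ \eb\zeta_1(1,y,z,y^2,yz,z^2)\big)\in\R^{26}
$$
is free on $K_1$ for every $\eb>0$. Redefine $d_i$ and $\alpha_i$ with $V$ in place of $V_0$. For small $\eb$ we still have $\alpha_i\ge0$.

{\it Step 3: Nash spirals.} For a linear form $l$ and a smooth scalar function $e$,
$$
\Cal D\big(\nu^{-1}e\,(\cos\nu l,\sin\nu l)\big)=e^2(l_y^2,\ l_z^2,\ -l_yl_z)+\nu^{-2}\Cal D(e).
$$
Take the four forms $y$, $z$, $y+z$, $y-z$, with the amplitudes $e_i=\zeta_2(\alpha_i+\nu^{-\mu})^{1/2}$. Here $\zeta_2\in C_0^\infty(\operatorname{int}K_1)$ equals one on $\operatorname{supp}\zeta$, and $\mu=\mu(\nu)>0$ is chosen so that $\nu^{-\mu}\to0$ slowly enough for $\nu^{-2}\Cal D(e_i)\to0$ in $C^\infty$. By \eqref{3.alpha}, the resulting maps $S_\nu$ with values in $\R^8$ satisfy $\Cal D(S_\nu)\to(d_1,d_2,d_3)$ in $C^\infty$ as $\nu\to\infty$.

Proposition \ref{Prop1.nash}, applied to $V$ on $\operatorname{int}K_1$, removes the remaining error. For large $\nu$ it gives an arbitrarily small correction $h$ such that $U=(V+h,S_\nu)$ satisfies the equation in \eqref{3.goal} and is free on $K_1$.

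Finally, the maps $U+(\psi^j-\psi,0)$ converge to $U$. They satisfy the $j$th version of that equation up to errors which tend to zero and are supported in a fixed compact subset of $\operatorname{int}K_1$. A second application of Proposition \ref{Prop1.nash} gives $U^j$.
\end{proof}

\section{The potential and the proof of the main theorem}\label{s4}
We now fix $\kappa$ and $\delta$ so small that the preceding results hold and the following is true for large $j$. The map $U^j$, extended by $(\psi^j,0)$ to $\Sigma_j$, has a third block which is nondegenerate on $K_2$, and $p^j\ge c>0$ on $K_2$, uniformly in $j$.

Undo the rescaling, use $(\psi,0)$ outside the copies of $K_1$, and divide by $\rho$. This defines for large $t$ a function $u(t,r)$ which is smooth for $0\le r\le1$ and vanishes at $r=1$. Since the norms $\tn\psi_k$ are finite and the $U^j$ converge,
\begin{equation}\label{4.symbol}
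|\partial_{t,r}^ku|\le C_k\lambda^{3/2}(\rho+\ell_-)^{-1}\ell_-^{-1-k},\qquad k\ge0.
\end{equation}

\begin{proposition}\label{Prop4.F} There is a potential $F$, with all the properties stated in Theorem \ref{Th0.main}, such that $u$ solves the equation in \eqref{0.eq} for $r>0$ and all large $t$.
\end{proposition}
\begin{proof} {\it Step 1: a homogeneous potential for each focus.} We follow \cite[Section 3]{Tao}. For $(v,v')\in\R^{20}\times\R^{14}$, let
$$
\bar P(v,v')=\delta\kappa(\mathfrak q(v)+|v'|^2)^3.
$$
By nondegeneracy, $U/|U|$ embeds $K_2$ into the unit sphere. Let $Y_X$ be the orthogonal complement of $U,U_y,U_z$ at the point $X$. For small $\eb_2$ and large $j$, the map
$$
(\sigma,X,n)\mapsto\sigma(U^j(X)+n),\qquad\sigma>0,\quad X\in\operatorname{int}K_2,\quad n\in Y_X,\quad|n|<\eb_2,
$$
is a diffeomorphism onto an open cone. In these coordinates put
$$
R_j=\sigma^6\chi\big(10|n|/\eb_2\big)\Big[p^j-\bar P(U^j)-n\cdot\big(\rho^4U^j_{yz}+\nabla\bar P(U^j)\big)\Big].
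$$
The bracket vanishes for $X\notin K_1$. So $R_j$ extends by zero to a smooth homogeneous function on $\R^{34}\setminus\{0\}$, and these functions converge in $C^\infty_{loc}$ as $j\to\infty$.

For $\sigma=1$, the potential $P_j=\bar P+R_j$ is a convex combination of $\bar P(U^j)$ and $p^j$, up to an error of order $\eb_2$. Hence $P_j\ge c|v|^6$ if $\eb_2$ is small. By construction, $P_j(U^j)=p^j$, and $\nabla P_j(U^j)+\rho^4U^j_{yz}$ is orthogonal to $Y_X$. By \eqref{1.tao}, the chain rule and Euler's identity, this vector is also orthogonal to $U^j,U^j_y,U^j_z$. Therefore
\begin{equation}\label{4.eq}
U^j_{yz}=-\rho^{-4}\nabla P_j(U^j)\quad\text{on }K_2.
\end{equation}

{\it Step 2: the rest of the solution avoids the modification.} By \eqref{4.symbol}, the inequality $|u|\ge1$ implies $\rho+\ell_-\le C\lambda^{1/2}$. At late times, such a point with $r>0$ therefore corresponds to some $X\in\Sigma_i$.

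Suppose that the value of $u$ there lies in $\operatorname{supp}R_j$ for some large $j$. Then the direction of $U^i_3(X)$ is within $C\eb_2+o(1)$ of the direction of $U_3^i(X_0)$ for some $X_0\in K_1$. For small $\eb_2$ and large $i,j$, condition 2 of Definition \ref{Def1.nd} forces $X\in K_2$.

{\it Step 3: gluing.} Different foci are distinguished by their amplitudes. Choose a positive function $H$, smooth away from zero and homogeneous of degree one, with $H(U(X))=\rho$ on $K_2$. Put $L=\frac2\delta\log H$. On the $i$th copy of $K_2$ we have $u=\lambda_i^{-1/2}U^i/\rho$, and so
\begin{equation}\label{4.L}
L(u)=i+o(1),\qquad i\to\infty.
\end{equation}
Take $0\le\theta_0\in C_0^\infty(-1,1)$, equal to one near zero, with $\sum_j\theta_0(\cdot-j)=1$. Let the numbers $c_j$ vanish for $j\le j_1$, equal one for $j\ge2j_1$, and be linear in between. For large $j_1$, define
$$
P(v)=\bar P(v)+\sum_jc_j\,\theta_0(L(v)-j)\,R_j(v),\qquad F=4P.
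$$
Then $P=\bar P$ for $|v|\le1$. At every point, $P$ is a convex combination of $\bar P$ and the $P_j$. Since the $R_j$ converge, conditions 1 and 3 of \eqref{0.F} hold, and $\sigma^{-6}P(\sigma v)\to\lim_jP_j(v)$. Because $\sum_j\theta_0'(\cdot-j)=0$,
$$
|v\cdot\nabla P-6P|\le C\delta^{-1}|v|^6\sup_j\max_{|v'|=1}\big|c_{j+1}R_{j+1}(v')-c_jR_j(v')\big|.
$$
The supremum tends to zero as $j_1\to\infty$. This gives $|v\cdot\nabla F-6F|\le\eb F$, and in particular condition 2.

It remains to check \eqref{1.null} at late times. On the $i$th copy of $K_2$, formula \eqref{4.L} shows that $P=P_i$ near the value of $u$. There the equation follows from \eqref{4.eq} and scale invariance. At all other points $\nabla P(u)=\nabla\bar P(u)$ by Step 2, the force vanishes, and $\rho u=(\psi,0)$. There the equation is \eqref{2.forced}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th0.main}] The function $u$ is smooth in $(t,r)$ up to $r=0$ and solves
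$$
u_{rr}+\frac2ru_r=u_{tt}+\nabla F(u).
$$
Comparing Taylor coefficients, we see that all its odd $r$-derivatives vanish at $r=0$. So $u$ is smooth in $(t,x)$. Estimate \eqref{4.symbol} also holds for the Cartesian derivatives. This is immediate for $r\ge\ell_-$. For $r\le\ell_-$ it follows, after rescaling by $\ell_-$, from the standard bounds for smooth even functions.

At time $t$ the scale $\lambda$ is comparable to $e^{-\beta t}$, with $\beta=\delta/2$. Integrating \eqref{4.symbol}, we get
$$
\|\nabla_{t,x}^ku(t)\|^2_{L^2}\le C\lambda^3\int_0^1\ell_-^{-2k-2}dr\le C\lambda^{2-2k},\qquad k\ge0.
$$
By interpolation, this is the upper bound in \eqref{0.growth}. In the same way, for $R\ge1$,
$$
\int_{\{\ell_-\ge R\lambda\}}|\nabla_{t,x}u|^2dx\le CR^{-3}.
$$
The radii $r$ with $\ell_-\le R\lambda$ form a set of length at most $CR\lambda$. Hence $\xi_u(t)\rightharpoonup0$ in $\Cal E$.

The energy is conserved and positive, so $\|\xi_u(t)\|_{\Cal E}\ge c>0$. Fix a large $R$. Apply the inequality $r^2|v(r)|^2\le C\|v\|_{L^2}\|v\|_{H^1}$, valid for radial $v$, to $v=|\nabla_{t,x}u|$. This gives
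$$
c\le\int_{\{\ell_-\le R\lambda\}}|\nabla_{t,x}u|^2dx\le CR\lambda\|\xi_u(t)\|_{\Cal E_1},
$$
which is the lower bound for $s=1$. For $s>1$, interpolate $\Cal E_1$ between $\Cal E_0$ and $\Cal E_s$. For $s<1$, interpolate it between $\Cal E_s$ and $\Cal E_2$. In both cases the upper bounds give the required lower bound. A shift of time completes the proof.
\end{proof}

\begin{remark}\label{Rem4.damp} By Proposition \ref{Prop1.upper}, our solution is bounded in $L^4(t,t+1;L^{12}(\Omega))$ uniformly in $t$. So a uniform Strichartz bound, whose absence is the main difficulty in \cite{KSZ}, does not by itself make a trajectory precompact. Also, if the term $\gamma\Dt u$ is added to \eqref{0.eq}, the solution with the same data converges to ours on finite time intervals as $\gamma\to0$. Hence no bound in $\Cal E_1$ for the damped systems can be uniform in both $t$ and $\gamma$, even for one fixed smooth datum.
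\end{remark}

\begin{remark}\label{Rem4.open} The large number of components is used to make the solution free and to separate its directions; we have not tried to minimize it. The potential is only asymptotically homogeneous, and we do not claim that it is convex. Our method does not decide whether the scalar equation $\Dt^2u-\Dx u+u^5=0$ in a ball has a non-precompact trajectory. Theorem \ref{Th0.main} shows that a proof of compactness, or of any subexponential bound, for that equation must use more than the conservation of energy, the Morawetz identities and the Strichartz estimates that follow from \eqref{0.F}.
\end{remark}

\end{document}
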